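\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathsf{M}}
\newcommand{\cN}{\mathsf{N}}
\newcommand{\cB}{\mathsf{B}}
\newcommand{\cD}{\mathsf{D}}
\newcommand{\cQ}{\mathsf{Q}}
\newcommand{\cR}{\mathsf{R}}
\newcommand{\cF}{\mathsf{F}}
\newcommand{\cA}{\mathsf{A}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Sm}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\VN}{\mathrm{VN}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
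\DeclareMathOperator{\re}{Re}

\title{On the isomorphism of radial and generator masas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the radial masa in the Hecke von Neumann algebra of $(\Z/2\Z)^{*L}$, $L\geq 3$, is freely complemented and isomorphic to the generator masa of a free group factor. This holds for every $q\in(0,1]$, once the one-dimensional summand present for small $q$ is removed. We also show that the radial masa of $\VN(\F_n)$, and the masa of any maximal cyclic subgroup of $\F_n$, is carried onto the generator masa by an automorphism.
\end{abstract}

\subjclass[2020]{Primary: 46L10, Secondary: 46L54}
\keywords{radial masa; generator masa; free complementation; Hecke von Neumann algebra}
\maketitle

\section{Introduction}

This paper determines the radial masas of Hecke von Neumann algebras and of free group factors up to isomorphism. Let $W=(\Z/2\Z)^{*L}$ with $L\geq3$, and let $q\in(0,1]$. Caspers, Skalski and Wasilewski \cite{CSW} proved that the sum of the Hecke generators generates a masa $\cB\subset\VN_q(W)$. In the factorial range $q\geq\frac1{L-1}$ they showed that $\cB$ is singular with Puk\'anszky invariant $\{\infty\}$, as is the generator masa of $\VN(\F_n)$. They also recalled the main open problem about the radial masa of $\VN(\F_n)$ itself: is it isomorphic to the generator masa?

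We answer this question positively, and we do the same for all Hecke deformations. If $z$ is the unit of the ${\rm II}_1$ summand of $\VN_q(W)$, so that $z=1$ in the factorial range, and $a$ is a free generator of $\F_2$, then
\[
\big(z\cB\subset z\VN_q(W)\big)\ \cong\ \big(W^*(a)\subset\VN(\F_2)\big)\qquad\text{for all } L\geq3,\ q\in(0,1]
\]
(Theorem \ref{Thm=Hecke}). For $2\leq n<\infty$ an automorphism of $\VN(\F_n)$ maps the radial masa onto the generator masa (Theorem \ref{Thm=Free}). The same holds for the masa generated by any non-trivial element of $\F_n$ which is not a proper power (Theorem \ref{Thm=Word}). In particular all these masas are freely complemented.

The radial masa of $\VN(\F_n)$ was known to be singular with Puk\'anszky invariant $\{\infty\}$ \cite{RadSing}, to be maximal amenable \cite{CFRW,Wen}, and to admit a Haar unitary free from it \cite{BDH}. It is not unitarily conjugate to the generator masa \cite{CFRW}, so our automorphism is outer. Free complementation of maximal amenable subalgebras is discussed in \cite{BP,BDH}. The closest earlier result is due to Shlyakhtenko \cite{ShFuchs}, who proved that the commutator masa of $\VN(\F_2)$ is freely complemented.

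Our proof owes much to OpenAI's isomorphism of the free group factors \cite{OAI} and to its reformulation in \cite{ShIso}, although no result of these papers is assumed. We take from them the plan of absorbing a free generator by flows which hardly move the given generators, the use of long products to construct such flows, and the final limiting argument. For polynomial derivations the flows go back to \cite{VoiCyc,ShMicro}. The new ingredients are a back-and-forth argument based on rotating the masa inside its small spectral projections, loosely inspired by Ornstein's isomorphism theory, and an absorption lemma which needs only an $L^2$-bound where \cite{ShIso} needs an approximate identity.

The paper is organised as follows. In Section 2 we integrate derivations with rapidly decaying coefficients. In Section 3 we prove a general criterion for free complementation. We verify it for the radial Hecke masa in Section 4 and for masas of free group factors in Section 5.

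\vspace{0.3cm}

\noindent{\bf Notation.} Von Neumann algebras have separable preduals and carry faithful normal tracial states $\tau$, preserved by all embeddings and automorphisms. We write $\E_\cB$ for the conditional expectation onto $\cB$, and $\Aut(\cM|\cB)$ for the group of automorphisms fixing $\cB$ pointwise. A subalgebra $\cB\subset\cM$ is {\bf freely complemented} if $\cM=\cB*\cQ$ for some $\cQ\subset\cM$. Semicircular elements have mean $0$ and variance $1$, and $\cF=\VN(\F_\infty)$. Two standard facts will be used.
\begin{enumerate}
\item[(F1)] If $\cA$ is hyperfinite then $\cA*\cF\cong\cF$. If $z$ is the unit of $\cN$ in $\cN\oplus\C$, then $z((\cN\oplus\C)*\cF)z=\cN*\cQ$ with $\cQ=z(\C^2*\cF)z\cong\cF$. See \cite{Dyk}, in particular Theorem 1.2, and \cite{RadFund}.
\item[(F2)] Let $S_1,S_2,\dots$ be free semicircular elements, free from $\cR$. Let $p_i$ be the minimal projections of a finite-dimensional abelian $\cD\subset\cR$. Then $\cR$ and the blocks $p_iS_jp_i$, $p_iS_jp_k+p_kS_jp_i$ $(i<k)$ are free with amalgamation over $\cD$, and $\tau(p_i)^{-1/2}p_iS_jp_i$ is semicircular in the corner of $p_i$. See \cite{ShVal}.
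\end{enumerate}

\section{Smooth derivations and their flows}

In this section we construct the automorphisms used later. Let $\cM=\cA_1*\dots*\cA_L$, where each $\cA_i$ is finite-dimensional, or is generated by a Haar unitary $u$, or is generated by a semicircular element $S$. The {\bf letters} of $\cA_i$ are, respectively, the members of a self-adjoint orthonormal basis of $\cA_i\ominus\C$, the elements $u$ and $u^*$, and the element $S$. A word is {\bf reduced} if it contains no $uu^*$, no $u^*u$, and no two adjacent letters from the same finite-dimensional $\cA_i$.

For a reduced word $w$ let $[w]$ be the product of its letters, with each maximal block $S^m$ replaced by the orthonormal Chebyshev polynomial $U_m(S)$. Put $[w]=0$ for other words. The non-zero $[w]$ form an orthonormal basis of $L^2(\cM)$. They span a $*$-algebra $\Pol$, which is the algebraic free product of the algebras generated by the letters of the $\cA_i$. For letters $a,b$ and reduced words $va$, $bw$ we have
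\begin{equation}\label{Eqn=Product}
[va][bw]=[vabw]+\sum_{c\text{ a letter}}\tau(abc^*)[vcw]+\tau(ab)[v][w].
\end{equation}
For $a=b=S$ this is the identity $U_mU_n=U_{m+n}+U_{m-1}U_{n-1}$.

Let $H_m$ be the span of the $[w]$ of length $m$, and $P_m$ the projection onto $H_m$. In $\cM\bar\otimes\cM^{\op}$ we have $(a\otimes b)(c\otimes d)=ac\otimes db$, and we denote the trace by $\tau_2$. The first part of the next lemma is Haagerup's inequality \cite{Haa} in the present setting.

\begin{lem}\label{Lem=RD}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item If $f\in H_k$ and $g\in H_m$, then $\|P_l(fg)\|_2\leq C\|f\|_2\|g\|_2$. The same holds in $\cM\bar\otimes\cM^{\op}$ for the decomposition into the spaces $H_k\otimes H_{k'}$.
\item If $v\in H_k$ and $l\geq i+j$, then the linear map $H_i\otimes H_j\to H_l$, $f\otimes g\mapsto P_l(fvg)$, has norm at most $C(k+1)\|v\|_2$.
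\end{enumerate}
\end{lem}
\begin{proof}
View $H_m$ inside $H_1^{\otimes m}$. By iterating \eqref{Eqn=Product}, the component of $fg$ in $H_{k+m-r}$ is obtained from $f\otimes g$ in three steps. We contract the $\lfloor r/2\rfloor$ innermost pairs of letters by the duality $\tau(ab)$. If $r$ is odd, we apply $a\otimes b\mapsto P_1(ab)$ to the next pair. Finally we discard non-reduced words. By the Cauchy--Schwarz inequality a contraction of two tensors has norm at most the product of their norms, and the other two steps are uniformly bounded. This gives (1); for tensors we treat both legs at once.

In (2), let the two products lower the length by $r$ and $r'$. Then $r+r'=i+j+k-l\leq k$, so there are at most $k+1$ terms. If $k\geq3$, then $\lceil r/2\rceil+\lceil r'/2\rceil<k$, so some letter of $v$ is untouched and separates the two operations. The term is then a contraction of an element of $H_i\otimes H_j$ against $v$, followed by uniformly bounded maps. If $k\leq2$, the operations involve only a bounded number of letters, and the estimate is immediate.
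\end{proof}

Put $\Lambda=\sum_m(1+m)P_m$ and $\|f\|_{(s)}=\|\Lambda^sf\|_2$. Let $\Sm\subset L^2(\cM)$ be the space on which all these norms are finite, and define $\Sm_2\subset L^2(\cM)\otimes L^2(\cM)$ in the same way using $\Lambda\otimes\Lambda$. By Lemma \ref{Lem=RD}(1) these are Fr\'echet $*$-algebras, continuously included in $\cM$ and $\cM\bar\otimes\cM^{\op}$. A series whose $m$-th term has length $O(m)$ and exponentially small $L^2$-norm converges in $\Sm$, respectively $\Sm_2$. Hence $e^{ix}\in\Sm$ for $x\in\Pol$. By the Neumann series,
\begin{equation}\label{Eqn=Inverse}
\Delta^{-1}\in\Sm_2\quad\text{whenever }\Delta\in\Pol\odot\Pol^{\op}\text{ is positive and invertible in }\cM\bar\otimes\cM^{\op}.
\end{equation}

We give $\Sm_2$ the bimodule structure $x\zeta y=(x\otimes y)\zeta$. We write $(a\otimes b)\#x=axb$ and $(a\otimes b)^\dagger=b^*\otimes a^*$.

\begin{dfn}
A {\bf smooth derivation} is a derivation $\partial:\Pol\to\Sm_2$. Its conjugate is the smooth derivation $\partial^\dagger(f)=\partial(f^*)^\dagger$, and $\partial$ is {\bf real} if $\partial^\dagger=\partial$. For $\kappa\in\Sm_2$ we put $\partial^\kappa(f)=\partial(f)\kappa$.
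\end{dfn}

Note that $\partial^\kappa$ is a smooth derivation, and that it is real if $\partial$ is real and $\kappa^\dagger=\kappa$. Every derivation on $\Pol$ satisfies
\begin{equation}\label{Eqn=Leibniz}
\partial[w]=\sum_{w=w'aw''}[w']\,\partial(a)\,[w''],
\end{equation}
where $a$ is a letter. For fixed $a$ and fixed $|w'|$, the map $[w'aw'']\mapsto[w']\otimes[w'']$ is an $L^2$-contraction. It follows that a smooth derivation extends continuously to $\Sm$. It also follows that the norm of $\tau_2\circ\partial$ on $H_m$ decays faster than any power of $m$, since it only involves the components of the $\partial(a)$ of total length $m-1$. So there is a unique $\xi=\dv\partial\in\Sm$, Voiculescu's conjugate variable \cite{VoiV}, with
\[
\tau(\xi f)=\tau_2(\partial f),\qquad f\in\Sm.
\]
We have $\dv\partial^\dagger=\xi^*$. Applying the Leibniz rule to $afb$ gives the usual formula
\begin{equation}\label{Eqn=Div}
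\dv\partial^{a\otimes b}=b\xi a-b\,(\tau\otimes\id)(\partial a)-(\id\otimes\tau)(\partial b)\,a,\qquad a,b\in\Sm.
\end{equation}

The algebra $\widetilde\cM=\cM*W^*(S)$, with $S$ semicircular, is again of the above form; denote its algebras by $\widetilde\Pol\subset\widetilde\Sm$. The map $\zeta\mapsto\zeta\#S$ is $L^2$-isometric and sends $\Sm_2$ continuously into $\widetilde\Sm$. For polynomial derivations the next result is in \cite{ShMicro}; see also \cite[Section 2]{ShIso}. The extension follows the method of Nelson's commutator theorem.

\begin{prop}\label{Prop=Flow}
Let $\partial$ be a real smooth derivation and $\xi=\dv\partial$. There are a continuous $*$-derivation $\delta$ of $\widetilde\Sm$ and a one-parameter group $(\alpha_t)$ in $\Aut(\widetilde\cM)$ such that
\[
\delta f=\partial(f)\#S\quad(f\in\Sm),\qquad\delta S=-\xi,\qquad\frac d{dt}\alpha_t(f)=\alpha_t(\delta f)\quad(f\in\widetilde\Sm).
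\]
\end{prop}
\begin{proof}
The first two formulas define a $*$-derivation $\delta:\widetilde\Pol\to\widetilde\Sm$. We claim that $\tau\circ\delta=0$. This functional vanishes on commutators and on $\Pol$, and it vanishes on $\C[S]$ because $\tau(\xi)=0$. It remains to test it on $f_1U_{n_1}(S)\cdots f_rU_{n_r}(S)$ with centred $f_j\in\Pol$ and $n_j\geq1$. Put $n=\sum n_j$. After a cyclic permutation, differentiating $f_j$ gives the pairing of $S$ with reduced words containing $n$ letters $S$. Differentiating $U_{n_j}(S)$ gives the pairing of $\xi$ with reduced words containing $n-1$ letters $S$. All terms therefore vanish unless $n=1$, in which case we get $\tau_2(\partial f_1)-\tau(\xi f_1)=0$. Thus $\delta$ is skew-symmetric.

From now on $P_m$ and $\Lambda$ refer to $\widetilde\cM$. For $l\geq m$, \eqref{Eqn=Leibniz} and Lemma \ref{Lem=RD}(2) give
\[
\|P_l\delta P_m\|\leq Cm\sum_a\sum_{k>l-m}(k+1)\|P_k\delta a\|_2.
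\]
By skew-symmetry we obtain, for all $l,m,s$,
\begin{equation}\label{Eqn=Bernstein}
\|P_l\delta P_m\|\leq C_s(1+\min(l,m))(1+|l-m|)^{-s}.
\end{equation}
So $\|\delta f\|_{(s)}\leq C_s\|f\|_{(s+1)}$, and $\delta$ extends to a $*$-derivation of $\widetilde\Sm$. For $l\geq m$ and $\rho=\frac{1+l}{1+m}$ we have $\rho^s-\rho^{-s}\leq2s\frac{l-m}{1+m}(1+l-m)^s$. By \eqref{Eqn=Bernstein} and Schur's test, $\Lambda^s\delta\Lambda^{-s}-\Lambda^{-s}\delta\Lambda^s$ is bounded. Therefore
\[
|\re\langle\Lambda^s\delta f,\Lambda^sf\rangle|\leq C_s\|f\|_{(s)}^2.
\]

Let $\delta_R$ be the compression of $\delta$ to $\bigoplus_{m\leq R}H_m$. The unitaries $e^{t\delta_R}$ satisfy $\|e^{t\delta_R}f\|_{(s)}\leq e^{C_s|t|}\|f\|_{(s)}$, uniformly in $R$. Since $\|(\delta-\delta_R)f\|_2\leq CR^{-1}\|f\|_{(2)}$, Duhamel's formula shows that $e^{t\delta_R}f$ converges in $L^2$ for $f\in\widetilde\Sm$, locally uniformly in $t$. By the uniform bounds it converges in $\widetilde\Sm$. The limit is a unitary group $\alpha_t$ which preserves $\widetilde\Sm$, commutes with the involution, and satisfies $\frac d{dt}\alpha_tf=\delta\alpha_tf=\alpha_t\delta f$ in $\widetilde\Sm$.

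Finally, $g(t)=\alpha_t(f_1)\alpha_t(f_2)-\alpha_t(f_1f_2)$ solves $\dot g=\delta g$ with $g(0)=0$. By skew-symmetry $g=0$. So $\alpha_t$ is a trace-preserving $*$-automorphism of $\widetilde\Sm$, and it extends to $\widetilde\cM$.
\end{proof}

We call $(\alpha_t)$ the {\bf flow} of $\partial$. It satisfies $\|\alpha_t(f)-f\|_2\leq|t|\,\|\delta f\|_2$. If $\partial h=0$, then the flow fixes $W^*(h)$, and hence $\partial$ vanishes on $W^*(h)\cap\Sm$.

\section{A criterion for free complementation}

Let $\cM$ be as in Section 2, let $h\in\Pol$ be self-adjoint or unitary, and put $\cB=W^*(h)$.

\begin{dfn}
We call $h$ {\bf admissible} if there is a self-adjoint $*$-polynomial $\psi$ in $h$, whose support projection $z$ is central in $\cM$ and belongs to $\Sm$, such that
\begin{enumerate}
\item[(a)] $\cN:=z\cM$ is a factor, $z\cB$ is diffuse, and $\dim(1-z)\cM\leq1$;
\item[(b)] $\partial_0h=\psi\otimes\psi$ for some smooth derivation $\partial_0$.
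\end{enumerate}
\end{dfn}

The projection $z$ is needed only for the non-factorial Hecke algebras; in all other applications $z=1$.

\begin{thm}\label{Thm=Core}
Let $h$ be admissible and put $\widehat\cM=\cM*\cF$. Then:
\begin{enumerate}
\item $\widehat\cM=\cB*\cQ$ for a subalgebra $\cQ\cong\cF$;
\item there is an isomorphism $\cN\to z\widehat\cM z$ which is the identity on $z\cB$.
\end{enumerate}
\end{thm}

We treat the two parts in turn.

\subsection{Proof of Theorem \ref{Thm=Core} part (1)}
Fix the unit circle, or a half-open interval containing the spectrum of $h$, and let $\ell$ be its length. Cut it into $2^n$ equal half-open arcs $I$, and put $p_I=z1_I(h)$. The unital algebras $\cD_n$ generated by the $p_I$ increase and generate $\cB$. For a finite-dimensional abelian algebra $\cD$ free from $S$ put
\[
S^{\cD}=\sum_p\tau(p)^{-1/2}pSp,
\]
where $p$ runs over the minimal projections of $\cD$.

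\begin{lem}\label{Lem=Rotation}
For every $t\in\mathbb R$ there are $\alpha_n\in\Aut(\widetilde\cM|\cB)$ such that
\[
\big\|\alpha_n(x)-e^{-itS^{\cD_n}}xe^{itS^{\cD_n}}\big\|_2\to0,\qquad x\in\cM.
\]
Moreover, there is a real smooth derivation $\partial$ with $\partial h=0$ and $\dv\partial\neq0$.
\end{lem}
\begin{proof}
Let $\xi_0=\dv\partial_0$, and let $\nu$ be the joint spectral measure of this vector for left and right multiplication by $h$. The numbers $\omega_n=\nu\{(s,s'):0<|s-s'|\leq\ell2^{-n}\}^{1/2}$ tend to $0$. Choose $K_n\to\infty$ with $K_n^3(\omega_n+2^{-n/2})\to0$. We regard $\psi$ as a function on the spectrum of $h$.

Call $I$ good if $\tau(p_I)\geq2^{-n}/K_n$ and $|\psi|\geq1/K_n$ on $I$. Since $\psi$ is continuous and has support projection $z$, the total trace of the $p_I$ for the other arcs tends to $0$. For good $I$ choose a continuous function $0\leq\phi_I\leq1_I$ and put $\chi_I=\phi_I/\psi$. Define
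\[
\vartheta_n=\sum_{I\text{ good}}\tau(p_I)^{-1/2}\chi_I(h)\otimes\chi_I(h),\qquad y_n=(\psi\otimes\psi)\vartheta_n,\qquad\kappa_n=i(h\otimes1-1\otimes h)\vartheta_n,
\]
and $Y_n=y_n\#S$. As functions of two variables, these satisfy $|\kappa_n|\leq\ell K_n^{5/2}2^{-n/2}$ and $|y_n\kappa_n|\leq\ell K_n^3$, and $\kappa_n(s,s')=0$ unless $0<|s-s'|\leq\ell2^{-n}$. Also $\|\tau(p_I)^{-1/2}p_I\otimes p_I\|_2^2=\tau(p_I)$. Taking each $\phi_I(h)$ sufficiently close to $p_I$ in $L^2$, we get
\begin{equation}\label{Eqn=Small}
\|Y_n-zS^{\cD_n}\|_2\to0,\qquad\|\kappa_n\|\to0,\qquad\|(y_n\kappa_n)\#\xi_0\|_2\to0.
\end{equation}
Now replace each $\chi_I(h)$ by a self-adjoint $*$-polynomial in $h$, so close in norm that \eqref{Eqn=Small} persists.

Let $\partial_{\rm in}(f)=i(f\otimes1-1\otimes f)$. This derivation is real and has divergence $0$. By (b), the smooth derivation $\partial_n'=\partial_{\rm in}^{y_n}-\partial_0^{\kappa_n}$ kills $h$. It also kills $h^*$, which is $h$ or $h^{-1}$. Therefore $\xi_n'=\dv\partial_n'$ is orthogonal to $\cB$.

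Both $\partial_{\rm in}$ and $\partial_0$ map $*$-polynomials in $h$ into $\cB\odot\cB$, and $\kappa_n$ changes sign under the tensor flip. So \eqref{Eqn=Div} shows that $\xi_n'-\kappa_n\#\xi_0\in\cB$. Consequently
\[
\xi_n'=(1-\E_\cB)(\kappa_n\#\xi_0),\qquad\|y_n\#\xi_n'\|_2\leq\|(y_n\kappa_n)\#\xi_0\|_2\to0.
\]

Let $\partial_n=\frac12(\partial_n'+\partial_n'^\dagger)$, and let $\delta_n$ and $\alpha^n_s$ be given by Proposition \ref{Prop=Flow}. The flow fixes $\cB$. Since $y_n^\dagger=y_n$, we have
\begin{equation}\label{Eqn=AlmostInner}
\|\delta_nY_n\|_2=\|y_n\#\dv\partial_n\|_2\to0,\qquad\|\delta_nf-i[f,Y_n]\|_2\to0\quad(f\in\Pol).
\end{equation}
The derivative of $s\mapsto e^{isY_n}\alpha^n_s(f)e^{-isY_n}$ has $L^2$-norm at most
\[
2\|f\|\,\|\alpha_s^n(Y_n)-Y_n\|_2+\|\delta_nf-i[f,Y_n]\|_2,
\]
which tends to $0$ uniformly for $|s|\leq|t|$. By \eqref{Eqn=Small}, $\|e^{itY_n}-e^{itzS^{\cD_n}}\|_2\to0$, and $(1-z)S^{\cD_n}$ commutes with $\cM$. Thus $\alpha_n=\alpha^n_t$ works for $x\in\Pol$, and by density for all $x\in\cM$.

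For the last assertion, note that $\|[f,S^{\cD_n}]\|_2^2=2\|f-\E_{\cD_n}f\|_2^2$. By (a) there is $f\in\Pol\setminus\cB$, and then $\partial_nf\neq0$ for large $n$, by \eqref{Eqn=Small} and \eqref{Eqn=AlmostInner}. The elements $\kappa=\kappa^\dagger$ span $\Sm_2$, so one of them satisfies $\tau_2(\partial_n(f)\kappa)\neq0$. Take $\partial=\partial_n^\kappa$.
\end{proof}

Put $\cM_1=\cM$ and $\cM_2=\cB$. The first assertion of Lemma \ref{Lem=Rotation} also holds with $\cM_2$ in place of $\cM$, with $\alpha_n=\id$. By (F1) there is a ${\rm II}_1$ factor $\cR$ with two decompositions
\[
\cR=\cM_1*\cQ_1=\cM_2*\cQ_2,\qquad\cQ_i\cong\cF.
\]
Let $\iota_i:\cB\to\cM_i\subset\cR$ be the resulting embeddings. Put $\cR_m=\cR*W^*(S_1,\dots,S_m)$ for $m\leq\infty$, with free semicircular $S_j$. We give $\Aut(\cR_\infty)$ its Polish topology of pointwise $L^2$-convergence. Let $G=\bigcup_{m<\infty}\Aut(\cR_m)$, where automorphisms of $\cR_m$ are extended by fixing $S_j$ for $j>m$.

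\begin{lem}\label{Lem=Step}
For every neighbourhood $V$ of the identity in $\Aut(\cR_\infty)$ there is $n(V)$ with the following property. Let $\{i,j\}=\{1,2\}$, and let $g_1,g_2\in G$ satisfy $g_1\iota_1=g_2\iota_2$ on $\cD_{n(V)}$. Then there is $g_j'\in G\cap g_jV$ such that, for every $n'$, some $g_i'\in G\cap g_iV$ satisfies $g_i'\iota_i=g_j'\iota_j$ on $\cD_{n'}$.
\end{lem}

The point is that $g_j'$ does not depend on $n'$.

\begin{proof}
Choose $m_0$, $\varepsilon>0$ and finite sets of contractions $F_k\subset\cM_k$ such that, for $k=1,2$, $V$ contains every automorphism which fixes $\cQ_k,S_1,\dots,S_{m_0}$ and moves each element of $F_k$ by less than $\varepsilon$ in $L^2$.

Let $S,S'$ be free semicircular elements. The law of $e^{itS}$ tends to the Haar measure as $t\to\infty$. So for some $t$ the unitary $e^{itS}$ is within $\varepsilon/4$ in $L^2$ of a Haar unitary in the factor $W^*(S,S')\cong\VN(\F_2)$. Any two Haar unitaries in a ${\rm II}_1$ factor are approximately unitarily conjugate. Hence $W^*(S,S')$ is generated by free Haar unitaries $v,v'$ with $\|v-e^{itS}\|_2<\varepsilon/3$.

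By (F2), $S^\cD$ and $S'^\cD$ are free semicircular elements commuting with $\cD$. Let $v^\cD$ be the image of $v$ under $S\mapsto S^\cD$, $S'\mapsto S'^\cD$. Composing the automorphisms of Lemma \ref{Lem=Rotation} with $\Ad v^{\cD_n}$, we find $n=n(V)$ and $\beta_k\in\Aut(\cM_k*W^*(S,S'))$, $k=1,2$, such that
\[
\beta_k|_\cB=\Ad v^{\cD_n},\qquad\|\beta_k(x)-x\|_2<\varepsilon\quad(x\in F_k).
\]

Now let $g_1,g_2$ be as in the statement, with $g_1,g_2\in\Aut(\cR_m)$ and $m\geq m_0$. Take $(S,S')=(S_{m+1},S_{m+2})$, and extend $\beta_k$ by fixing $\cQ_k$ and the other $S_l$. Then $\beta_k\in G\cap V$. Put $\cD=g_1\iota_1(\cD_n)=g_2\iota_2(\cD_n)$. Since $g_k$ fixes $S$ and $S'$,
\[
g_k\beta_k\iota_k=\Ad(v^\cD)\circ g_k\iota_k,\qquad k=1,2.
\]
We set $g_j'=g_j\beta_j$.

Given $n'\geq n$, choose a unitary $u$ in the factor $\cR_m$ with $\Ad(u)g_i\iota_i=g_j\iota_j$ on $\cD_{n'}$. It commutes with $\cD$. By (F2),
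\[
\cR_{m+2}=\cR_m*_\cD\big(\cD\otimes W^*(v^\cD)\big)*_\cD\cR'
\]
for some $\cR'$. The element $v^\cD u$ is again a Haar unitary which commutes with $\cD$, is independent of it, and is free from $\cR_m$ over $\cD$. So there is $\gamma\in\Aut(\cR_{m+2}|\cR_m)$ with $\gamma(v^\cD)=v^\cD u$. Put $g_i'=\gamma g_i\beta_i$. On $\cD_{n'}$ we have
\[
g_i'\iota_i=\Ad(v^\cD u)g_i\iota_i=\Ad(v^\cD)g_j\iota_j=g_j'\iota_j.
\]
Finally, $g_i^{-1}\gamma g_i$ fixes $\cR_m$, so $g_i^{-1}g_i'=(g_i^{-1}\gamma g_i)\beta_i\in V$.
\end{proof}

\noindent{\it Proof of Theorem \ref{Thm=Core} (1).}
Fix a complete metric on $\Aut(\cR_\infty)$, and read the index of $\iota_k$ modulo $2$. We construct $g_k\in G$ and decreasing neighbourhoods $V_k$ of the identity such that $g_kV_k^2$ has diameter at most $2^{-k}$ and
\begin{enumerate}
\item[$(*_k)$] for every $n$ there is $g\in G\cap g_kV_k$ with $g\iota_k=g_{k+1}\iota_{k+1}$ on $\cD_n$.
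\end{enumerate}
Start with $g_1=\id$ and a small $V_1$. The embeddings $\iota_1,\iota_2$ are unitarily conjugate in $\cR$ on $\cD_{n(V_1)}$, so Lemma \ref{Lem=Step} yields $g_2$ satisfying $(*_1)$.

Given $(*_k)$, choose $V_{k+1}$, and let $\tilde g_k$ be provided by $(*_k)$ for $n=\max(k,n(V_{k+1}))$. Lemma \ref{Lem=Step}, applied to $\tilde g_k$ and $g_{k+1}$, gives $g_{k+2}\in\tilde g_kV_{k+1}\subset g_kV_k^2$ satisfying $(*_{k+1})$.

Both $\tilde g_k$ and $g_{k+2}$ are within $2^{-k}$ of $g_k$. So the odd and even subsequences converge to automorphisms $g$ and $g'$, and $g\iota_1=g'\iota_2$ on every $\cD_n$, hence on $\cB$. Now $\iota_2(\cB)$ has a free complement isomorphic to $\cF$ in $\cR_\infty$, so $\iota_1(\cB)$ has one too. The inclusion $\iota_1(\cB)\subset\cR_\infty$ is isomorphic to $\cB\subset\widehat\cM$.\qed

\subsection{Proof of Theorem \ref{Thm=Core} part (2)}
If $\partial$ is real and $\partial h=0$, then $\partial z=0$. By (a), $\partial f=\partial(zfz)=z\partial(f)z$ for $f\in\Sm$, and $\dv\partial\in\cN$. We first construct such derivations which are small but have divergence of norm one.

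\begin{lem}\label{Lem=Sequence}
There are real smooth derivations $\partial_n$ with $\partial_nh=0$ such that, with $\xi_n=\dv\partial_n$,
\[
\|\partial_nf\|_2\to0\quad(f\in\Pol),\qquad\|\xi_n\|_2=1,\qquad\sup_n\|\partial_n\xi_n\|_2<\infty.
\]
\end{lem}
\begin{proof}
Let $\partial$ be as in the last assertion of Lemma \ref{Lem=Rotation}, and $\xi=\dv\partial$. The unitaries of $\Sm$ span a dense subspace of $L^2(\cM)$, so one of them, $u$, satisfies $\tau(\xi u^*)\neq0$. After scaling $\partial$ we may assume that $\xi$, $\partial u$ and $\partial\xi$ are contractions. Put $\lambda=|\tau(\xi u^*)|$.

Fix $n\geq2$. Let $t_1,t_2,\dots$ be independent and uniformly distributed on $[0,T]$, and put $b_j=ze^{it_j(h+h^*)}$. Then $b_j\in\cB\cap\Sm$, so $\partial b_j=0$. In this proof $o(1)$ denotes convergence to $0$ in probability as $T\to\infty$.

The law of $z(h+h^*)$ in $\cN$ has no atoms. By Wiener's lemma, the mean of $|\tau(b_1^*b_2)|^2$ tends to $0$. This mean is the squared Hilbert--Schmidt norm of the covariance operator of the random vector $b_1\in L^2(\cM)$. Hence the mean of $|\tau(yb_1)|^2$ tends to $0$ uniformly for $\|y\|_2\leq1$. By conditioning we obtain:
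\begin{enumerate}
\item[($\star$)] the trace of a product of fixed elements of $\cM$ and of elements $b_j,b_j^*$ is $o(1)$ if some index $j$ occurs exactly once.
\end{enumerate}

Let $x_1,\dots,x_n\in\cM$ and $\zeta_1,\dots,\zeta_n\in\cM\bar\otimes\cM^{\op}$ be fixed contractions, and put
\[
Z_j=(x_1b_1\cdots x_{j-1}b_{j-1}\otimes b_jx_{j+1}\cdots b_{n-1}x_n)\zeta_j.
\]
We claim that
\begin{equation}\label{Eqn=L4}
\Big\|\sum_jZ_j\Big\|_4^4\leq3n^2+o(1).
\end{equation}
Consider $\tau_2(Z_{j_1}^*Z_{j_2}Z_{j_3}^*Z_{j_4})$. If the largest index $j$ occurs once, then $b_{j-1}$ occurs exactly once in the first leg. If the smallest index $j$ occurs once, then $b_j$ occurs exactly once in the second leg. In either case the term is $o(1)$ by ($\star$), after approximating the $\zeta_j$ in $L^4$ by algebraic tensors. At most $3n^2$ quadruples remain, and each contributes at most $1$.

Now put
\[
g_j=ub_1\cdots ub_{j-1},\qquad g_j'=b_ju\cdots b_{n-1}u,\qquad\kappa=\sum_{j=1}^ng_j'\otimes g_j,\qquad\Xi=\dv\partial^\kappa,
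\]
with $g_1=g_n'=1$. The contraction $w=g_jug_j'$ does not depend on $j$. By \eqref{Eqn=Div},
\[
\Xi=\sum_jg_j\xi g_j'-\sum_{j<l}g_j\,\sigma(b_ju\cdots ub_{l-1})\,g_l',\qquad\sigma(x)=(\tau\otimes\id)(x\,\partial u)+(\id\otimes\tau)(\partial u\,x).
\]
As $\partial u\in\Sm_2$, the map $\sigma:L^2(\cM)\to(\Sm,\|\cdot\|_{(s)})$ is Hilbert--Schmidt for every $s$. By ($\star$), each $\sigma(b_ju\cdots ub_{l-1})$ is therefore $o(1)$ in $\Sm$. Since $\|\partial g_j\|,\|\partial g_l'\|\leq n$, both the second sum and its image under $\partial$ are $o(1)$ in norm.

We have $\tau(g_j\xi g_j'w^*)=\tau(\xi u^*)$ for every $j$. Moreover \eqref{Eqn=L4} applies to each $\partial(g_j\xi g_j')$ and to the flip of $\kappa$. So we can choose $T$ and $t_1,\dots,t_{n-1}$ such that
\[
\|\Xi\|_2\geq\lambda n/2,\qquad\|\partial\Xi\|_4\leq2n^{3/2},\qquad\|\kappa\|_4\leq2n^{1/2}.
\]

Write $\kappa=\kappa_1+i\kappa_2$ with $\kappa_k^\dagger=\kappa_k$. The divergences $\Xi_k$ of the real derivations $\partial^{\kappa_k}$ are the real and imaginary parts of $\Xi$. The two $L^4$-bounds pass to $\partial\Xi_k$ and $\kappa_k$, and $\|\Xi_k\|_2\geq\lambda n/4$ for one value of $k$. For this $k$ put $\partial_n=\partial^{\kappa_k}/\|\Xi_k\|_2$. Then $\|\xi_n\|_2=1$ and
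\[
\|\partial_nf\|_2\leq\frac{8\|\partial f\|}{\lambda\sqrt n},\qquad\|\partial_n\xi_n\|_2\leq\frac{\|\partial\Xi_k\|_4\|\kappa_k\|_4}{\|\Xi_k\|_2^2}\leq\frac{64}{\lambda^2}.\qedhere
\]
\end{proof}

Call a sequence $(\theta_k)$ in $\Aut(\widetilde\cM|\cB)$ {\bf null} if $\|\theta_k(x)-x\|_2\to0$ for all $x\in\cM$.

\begin{lem}\label{Lem=Absorb}
Let $X=zSz$. There is a null sequence with $\|\theta_k(X)-\E_\cM\theta_k(X)\|_2\to0$.
\end{lem}
\begin{proof}
Write $\E=\E_\cM$. For $y\in L^2(\widetilde\cM)$ put
\[
c(y)=\sup\big\{\limsup_k\|\E\theta_k(y)\|_2:(\theta_k)\text{ null}\big\}.
\]
This is a seminorm bounded by $\|\cdot\|_2$. By a diagonal argument it suffices to show that $c_0:=c(X)$ equals $\|X\|_2$. We use three properties of $c$.

First, for a null sequence $\theta_k(\E y)\to\E y$ and $\langle\theta_k(y-\E y),\E y\rangle\to0$. Hence
\begin{equation}\label{Eqn=Pyth}
c(y)^2=\|\E y\|_2^2+c(y-\E y)^2.
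\end{equation}
Second, the termwise composition of null sequences is null, so a diagonal argument gives
\begin{equation}\label{Eqn=Mono}
\limsup_nc(\alpha_ny)\leq c(y)\quad\text{for every null sequence }(\alpha_n).
\end{equation}
Third, for a unitary $u\in\cM$ let $\gamma_u\in\Aut(\widetilde\cM|\cM)$ send $S$ to $uSu^*$. The unitary operator $\pi_u(y)=u^*\gamma_u(y)u$ preserves $c$ and fixes $X$.

By the Hahn--Banach theorem, the closed convex set
\[
\{\eta\in L^2(\widetilde\cM):\re\langle X,\eta\rangle=c_0,\ \re\langle y,\eta\rangle\leq c(y)\text{ for all }y\}
\]
is non-empty. It is invariant under every $\pi_u$ and, by \eqref{Eqn=Pyth}, under $1-\E$. Its element $\eta$ of least norm therefore satisfies $\pi_u\eta=\eta$ and $\E\eta=0$.

On $\mathcal H=(L^2(\cN)\otimes L^2(\cN))\#S$ the operator $\pi_u$ acts as $\Ad u^*\otimes\Ad u^*$. The only invariant vectors of $\mathcal H$ are the multiples of $X$. Indeed, an invariant vector is a Hilbert--Schmidt operator commuting with all $\Ad u$, so it is enough to see that a finite-dimensional invariant subspace of $L^2(\cN)$ lies in $\C z$. For a projection $p\in\cN$ of small trace, $\Ad(1-2p)$ acts on such a subspace as an involution close to the identity, hence as the identity. These projections generate the ${\rm II}_1$ factor $\cN$, which proves the claim. Thus the projection of $\eta$ onto $\mathcal H$ is $\mu X$, with $\re\mu=c_0/\|X\|_2^2$.

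Let $\delta_n$ and $\alpha_t^n$ correspond to the derivations of Lemma \ref{Lem=Sequence}. For fixed $t$ the sequence $(\alpha^n_t)_n$ is null. We have $\delta_nX=-\xi_n$, and the vectors $\delta_n^2X=-\partial_n(\xi_n)\#S$ form a bounded sequence in $\mathcal H$. Skew-symmetry gives $\langle\delta_n^2X,X\rangle=-1$, so
\[
\re\langle\delta_n^2X,\eta\rangle=-c_0/\|X\|_2^2.
\]
For $y\in\widetilde\Pol$ we have $\sup_n\|\delta_ny\|_2<\infty$. By density, $\sup_n\|\alpha_s^n\eta-\eta\|_2\to0$ as $s\to0$. Taylor's formula
\[
\alpha_t^nX=X-t\xi_n+\int_0^t(t-s)\,\alpha_s^n(\delta_n^2X)\,ds
\]
now gives, uniformly in $n$ as $t\downarrow0$,
\[
\|\E\alpha_t^nX\|_2=t+O(t^2),\qquad c\big((1-\E)\alpha_t^nX\big)\geq\re\langle\alpha_t^nX,\eta\rangle=c_0-\frac{t^2c_0}{2\|X\|_2^2}+o(t^2).
\]
By \eqref{Eqn=Mono} and \eqref{Eqn=Pyth},
\[
c_0^2\geq t^2+c_0^2-t^2c_0^2/\|X\|_2^2+o(t^2).
\]
Dividing by $t^2$ and letting $t\to0$ yields $c_0\geq\|X\|_2$.
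\end{proof}

\noindent{\it Proof of Theorem \ref{Thm=Core} (2).}
Write $\widehat\cM=\cM*W^*(S_1,S_2,\dots)$, and put $\widehat\cN=z\widehat\cM z$ and $X_1=\tau(z)^{-1/2}zS_1z$. Then
\[
\widehat\cN=\cN*W^*(X_1,X_2,\dots)
\]
for a free semicircular family beginning with $X_1$. This is clear if $z=1$. Otherwise, by (F2), the elements $S_j-zS_jz+zS_{j+1}z$ form a free semicircular family which is free from $W^*(\cM,X_1)=(\cN*W^*(X_1))\oplus\C$ and generates $\widehat\cM$ together with it, so (F1) applies.

Apply Lemma \ref{Lem=Absorb} with $S=S_1$, extend the automorphisms to $\widehat\cM$, and restrict them to $\widehat\cN$. We obtain elements of $\Aut(\widehat\cN|z\cB)$ which move a given finite subset of $\cN$ arbitrarily little and send $X_1$ arbitrarily close to $\cN$, in $L^2$.

For $j\leq m$, the same statement in $\cN*W^*(X_j,X_{m+1},X_{m+2},\dots)$ lets us do this for $X_j$ while fixing the other $X_l$ with $l\leq m$. We compose such automorphisms for $j=1,\dots,m$, each time adding to the finite set the elements of $\cN$ obtained earlier. In this way $X_1,\dots,X_m$ are sent close to $\cN$ simultaneously. Approximating by polynomials, we conclude that any finite subset of $\widehat\cN$ can be sent arbitrarily close to $\cN$ by an element of $\Aut(\widehat\cN|z\cB)$ which moves a given finite subset of $\cN$ arbitrarily little.

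This is the approximation property of \cite{ShIso}, and we finish as in that paper. Let $(x_j)$ and $(y_j)$ be $L^2$-dense sequences in $\cN$ and $\widehat\cN$, and let $\Theta_0=\id$. Inductively choose $\theta_k\in\Aut(\widehat\cN|z\cB)$ and $x_{k,j}\in\cN$ with
\[
\|\theta_k\Theta_{k-1}^{-1}(y_j)-x_{k,j}\|_2<2^{-k}\qquad(j\leq k),
\]
such that $\theta_k$ moves $x_1,\dots,x_k$ and all $x_{l,j}$ with $l<k$ by less than $2^{-k}$. Put $\Theta_k=\Theta_{k-1}\theta_k^{-1}$. On $\cN$ the maps $\Theta_k$ converge pointwise in $L^2$ to an embedding $\Theta$ fixing $z\cB$, and $\|\Theta(x_{k,j})-y_j\|_2<2^{1-k}$. Hence $\Theta$ is onto.\qed

\subsection{Consequences of Theorem \ref{Thm=Core}}

\begin{cor}\label{Cor=Generator}
Let $h$ be admissible. Then $\cN=z\cB*\cQ$ with $\cQ\cong\cF$. If $2\leq n\leq\infty$ and $a$ is a free generator of $\F_n$, then every trace-preserving isomorphism $z\cB\to W^*(a)$ extends to an isomorphism $\cN\to\VN(\F_n)$.
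\end{cor}
\begin{proof}
By Theorem \ref{Thm=Core}(1) and (F1), $z\cB$ has a free complement isomorphic to $\cF$ in $z\widehat\cM z$. By part (2) the same is true in $\cN$. For finite $n$ the unitary $a\in\VN(\F_n)$ is itself admissible with $\psi=1$: let $\partial_0a=1\otimes1$, and let $\partial_0$ kill the other generators. So $W^*(a)$ has a free complement isomorphic to $\cF$, and for $n=\infty$ this is obvious. Now take the free product of the given isomorphism with an isomorphism between the complements.
\end{proof}

\section{The radial Hecke masa}

In this section we verify admissibility for sums of free projections. Put $d(f)=f\otimes1-1\otimes f$ and
\[
\mathcal I_h=\{\partial h:\partial\text{ a smooth derivation}\}.
\]
This is a right ideal of $\Sm_2$. Suppose that $h=\sum x_i$ with $x_i\in\cA_i\cap\Pol$. The derivation equal to $d$ on $\cA_i\cap\Pol$ and to $0$ on the other factors shows that $d(x_i)\in\mathcal I_h$. Since $d(fg)=d(f)(g\otimes1)+d(g)(1\otimes f)$, it follows that
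\begin{equation}\label{Eqn=Ideal}
d(f)\in\mathcal I_h\quad\text{for every polynomial }f\text{ in }x_1,\dots,x_L.
\end{equation}

\begin{lem}\label{Lem=Gap}
Let $x,x'$ be free self-adjoint elements with atomless laws in a tracial von Neumann algebra $\cR$. Then $d(x)^2+d(x')^2$ is invertible in $\cR\bar\otimes\cR^{\op}$.
\end{lem}
\begin{proof}
Otherwise there are unit vectors in the bimodule $L^2(\cR)\otimes L^2(\cR)$ which asymptotically commute with $x$ and $x'$, and hence with $C^*(x)$ and $C^*(x')$. The distribution functions are continuous, so each of these $C^*$-algebras contains a Haar unitary. These two unitaries generate a copy of $\F_2$. By Fell's absorption principle it acts on the bimodule, by conjugation, as a multiple of the regular representation. This contradicts the non-amenability of $\F_2$.
\end{proof}

\begin{prop}\label{Prop=Projections}
Let $L\geq3$, let $e_i\in\cA_i\cap\Pol$ be projections of the same trace $t\in(0,\frac12]$, and put $h=\sum_{i=1}^Le_i$. Then $h\otimes h\in\mathcal I_h$. The only possible atom of the law of $h$ is at $0$, and there is none if $Lt\geq1$.
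\end{prop}
\begin{proof}
The elements $x=e_1e_2e_1$ and $x'=e_1e_3e_1$ are free in $e_1\cM e_1$ \cite{NS}. Their laws there can have atoms only at $0$ and $1$, corresponding to $e_1\wedge(1-e_j)$ and $e_1\wedge e_j$ \cite[Example 3.6.7]{VDN}. These projections vanish, because $t+(1-t)\leq1$ and $2t\leq1$.

Let $e=e_1\otimes e_1$ and $\Delta=(d(x)^2+d(x')^2)e$. By Lemma \ref{Lem=Gap}, the positive element $\Delta+1-e$ is invertible. By \eqref{Eqn=Inverse} and \eqref{Eqn=Ideal}, $e=\Delta(\Delta+1-e)^{-1}\in\mathcal I_h$. Hence
\[
e_1\otimes1=e+d(e_1)(e_1\otimes1)\in\mathcal I_h.
\]
By symmetry $e_i\otimes1\in\mathcal I_h$ for all $i$, so $h\otimes h\in\mathcal I_h$.

By \cite[Theorem 7.4]{BV}, an atom of $\mu_1\boxplus\dots\boxplus\mu_L$ has the form $\sum c_i$ with $\sum(1-\mu_i(\{c_i\}))<1$. Here the latter sum equals $Lt$ if all $c_i=0$, and is at least $(1-t)+(L-1)t>1$ otherwise.
\end{proof}

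Let $W=(\Z/2\Z)^{*L}$ with $L\geq3$, and let $q\in(0,1]$. The Hecke von Neumann algebra $\VN_q(W)$ is the free product of $L$ two-dimensional algebras. These are generated by self-adjoint elements $T_s$, indexed by the generators of $W$, with
\[
\tau(T_s)=0,\qquad T_s^2=1+(q^{1/2}-q^{-1/2})T_s.
\]
The $T_s$ are the letters, and $[w]=T_w$. The {\bf radial masa} is $\cB=W^*(\sum_sT_s)$ \cite{CSW}. By \cite{Gar}, $\VN_q(W)$ is a ${\rm II}_1$ factor for $q\geq\frac1{L-1}$, and otherwise it is the direct sum of a ${\rm II}_1$ factor and $\C$. Let $z$ be the unit of the ${\rm II}_1$ summand.

\begin{thm}\label{Thm=Hecke}
For all $L\geq3$ and $q\in(0,1]$ we have $z\in\cB$ and
\[
z\VN_q(W)=z\cB*\cQ,\qquad\cQ\cong\VN(\F_\infty).
\]
The inclusion $z\cB\subset z\VN_q(W)$ is isomorphic to that of the generator masa in $\VN(\F_n)$, for every $2\leq n\leq\infty$.
\end{thm}
\begin{proof}
We have $T_s=q^{1/2}-(q^{1/2}+q^{-1/2})e_s$ for a projection $e_s$ of trace $\frac q{1+q}\leq\frac12$. So $\cB=W^*(h)$ with $h=\sum e_s$.

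The kernel projection of $h$ is killed by every $e_s$. It is therefore central and minimal if it is non-zero, and so it is dominated by $1-z$. If $q<\frac1{L-1}$, the element $\sum_wq^{|w|/2}T_w$ belongs to $\Sm$, since its component of length $m\geq1$ has squared norm $L(L-1)^{m-1}q^m$. It is an eigenvector of each $T_s$ with eigenvalue $q^{1/2}$, so it is killed by $h$. It is thus a non-zero multiple of $1-z$.

In all cases, then, $z$ is the support of $h$ and lies in $\Sm$. By Proposition \ref{Prop=Projections}, $h$ is admissible with $\psi=h$. Corollary \ref{Cor=Generator} applies.
\end{proof}

\begin{rmk}
The theorem transfers all properties of the generator masa to $z\cB$. It recovers the singularity and the Puk\'anszky invariant found in \cite{CSW}, now for every $q$, and it shows that $z\cB$ is maximal amenable \cite{Popa}. The condition $L\geq3$ is necessary, since $\VN_q(W)$ is of type I for $L=2$.
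\end{rmk}

\begin{cor}
Let $m\geq2$ and $L\geq\max(m,3)$. The radial masa of $\VN((\Z/m\Z)^{*L})$ studied in \cite{Tre,BR}, generated by the sum of all non-trivial elements of the $L$ free factors, is isomorphic to the generator masa of $\VN(\F_2)$.
\end{cor}
\begin{proof}
The group is ICC, and the sum equals $m\sum e_i-L$ for projections $e_i$ of trace $1/m$. By Proposition \ref{Prop=Projections}, $h=\sum e_i$ is admissible with $\psi=h$ and $z=1$.
\end{proof}

\section{Masas in free group factors}

In this section $2\leq n<\infty$, and $a_1,\dots,a_n$ are the free generators of $\F_n$.

\subsection{Case of the radial masa}

\begin{thm}\label{Thm=Free}
There is an automorphism of $\VN(\F_n)$ which maps the radial masa $W^*\big(\sum_i(a_i+a_i^*)\big)$ onto the generator masa $W^*(a_1)$.
\end{thm}
\begin{proof}
The elements $x_i=a_i+a_i^*$ have atomless laws, and so does $h=\sum x_i$, by \cite{BV}. By Lemma \ref{Lem=Gap}, \eqref{Eqn=Inverse} and \eqref{Eqn=Ideal}, the right ideal $\mathcal I_h$ contains the invertible element $d(x_1)^2+d(x_2)^2$ of $\Sm_2$. Thus $h$ is admissible with $\psi=1$, and Corollary \ref{Cor=Generator} applies.
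\end{proof}

The same proof works for $\sum_i\lambda_i(a_i+a_i^*)$ with real weights, at least two of which are non-zero.

\subsection{Case of a cyclic subgroup}

For the commutator in $\F_2$, the free complementation in the next theorem is the main technical result of \cite{ShFuchs}.

\begin{thm}\label{Thm=Word}
Let $e\neq w\in\F_n$. There is an automorphism of $\VN(\F_n)$ sending $w$ to $a_1$ if and only if $w$ is not a proper power.
\end{thm}
\begin{proof}
If $w$ is a proper power, then $W^*(w)$ is not a masa. Conversely, assume that $w$ is not a proper power. We may take it cyclically reduced, of length $m$. By Corollary \ref{Cor=Generator} it is enough to show that $1\otimes1\in\mathcal I_w$.

Let $\partial_i$ be the derivation with $\partial_ia_j=\delta_{ij}\,1\otimes a_i$. Then $\partial_iw=(1\otimes w)\iota(w_i)$, where $w_i\in\C[\F_n]$ is the $i$-th Fox derivative of $w$ and $\iota$ is the trace-preserving embedding given by $\iota(g)=g\otimes g^{-1}$. By \eqref{Eqn=Inverse} it suffices to prove that $\sum w_iw_i^*$ is invertible in $\VN(\F_n)$. Equivalently, the bounded operator $\Phi f=(fw_1,\dots,fw_n)$ on $\ell^2(\F_n)$ should be bounded below.

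In the Cayley tree, $\Phi f$ is the $1$-chain $\sum_gf(g)[g,gw]$, where $[g,gw]$ now denotes the geodesic segment. Its boundary is $fw-f$, so $\|fw-f\|_2\leq C\|\Phi f\|_2$.

The segments $[g,gw]$ with $g$ in one coset of $\langle w\rangle$ tile a line. Lines coming from different cosets cannot share a segment of length $m$. Indeed, otherwise $gwg^{-1}$ and $g'w^{\pm1}g'^{-1}$ would agree at a vertex and hence be equal. Then $g^{-1}g'$ would normalise $\langle w\rangle$, and so belong to it, as $w$ is not a proper power.

Let $Z$ be the set of those $g$ for which $[g,gw]$ is at distance less than $m$ from the point of its line nearest to $e$. Each coset contains at most three elements of $Z$. The segments with $g\notin Z$ have no edges in common, because the geodesic from a common edge to $e$ would follow two different lines for $m$ steps. Hence
\[
\|f1_{Z^c}\|_2\leq\|\Phi(f1_{Z^c})\|_2\leq\|\Phi f\|_2+\|\Phi\|\,\|f1_Z\|_2.
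\]
For $\phi\in\ell^2(\Z)$ we have $\sup|\phi|^2\leq2\|\phi\|_2\|\phi(\cdot+1)-\phi\|_2$. Applying this on each coset and summing gives
\[
\|f1_Z\|_2^2\leq6\|f\|_2\|fw-f\|_2\leq6C\|f\|_2\|\Phi f\|_2.
\]
These two estimates rule out unit vectors $f_k$ with $\Phi f_k\to0$.
\end{proof}

\begin{rmk}
We do not decide Popa's general question of whether every maximal amenable subalgebra of a free group factor is freely complemented (see \cite{BP,BDH}). Our criterion requires a polynomial generator. Nor does it cover the generator masas of the $q$-Gaussian algebras considered in \cite{CSW}. Are these freely complemented for all $q\in(-1,1)$ when the number of generators is finite?
\end{rmk}

\end{document}
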